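# Curves and rational points on smooth hypersurfaces at the square-root barrier

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be any smooth hypersurface of degree $d$ in $N\ge 2d+1$ variables. Over $\mathbb C$, we prove that the space of rational curves of each degree on $X$ is irreducible of the expected dimension. Over a global function field of characteristic prime to $d$, with constant field large in terms of $d$, we prove the Hasse principle, weak approximation and the Manin–Peyre asymptotic. For the asymptotic with equidistribution, the bound $2d+1$ is optimal. The best previous bound for all smooth hypersurfaces was quadratic in $d$. We also answer a question of Beheshti and Mukhopadhyay on lines with high contact.

## 1. Introduction

Throughout, $X\subset\mathbb P^n$ is a smooth hypersurface of degree $d\ge2$, and $N=n+1$ is the number of variables. The characteristic $p\geq0$ does not divide $d$.

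Does smoothness of $X$ force its spaces of curves to have the expected dimension? For lines this is the Debarre–de Jong conjecture, recently proved by Yu [Y]. Beheshti and Mukhopadhyay [BM] ask the same question for lines with prescribed contact. We treat curves of all degrees, together with the finer problem of counting them over a fixed finite field.

### Previous results

For *general* $X$, spaces of rational curves were studied by Harris–Roth–Starr [HRS] and Riedl–Yang [RY]. For *arbitrary* smooth $X$ the following was known.

- Coskun and Starr [CS] treated cubics. Beheshti and Riedl [BR] treated curves of degree $e$ when $d\le (n+e)/(e+1)$.
- Birch's method [Bi], carried over to function fields by Lee [L], needs exponentially many variables. Following Browning–Vishe [BV], Browning and Sawin [BS] used it to obtain irreducibility and the expected dimension in all degrees when $N>(2d-1)2^{d-1}$. Hase-Liu [H1] extended the method to higher genus.
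- Hase-Liu [H2] recently proved Birch's theorem over $\mathbb F_q(t)$ with a number of variables *quadratic* in $d$, for $p>d$ and $q$ large. He has announced corresponding results on spaces of morphisms (see [Mi, §1]).

For Fermat hypersurfaces and Waring's problem, Sawin [Sa] reached $N\ge 4d-5$ when $d\ge5$ and $p,q$ are large.

### New results

**Theorem A.** *Let the ground field be algebraically closed.*

1. *Let $e\ge1$, and suppose $p=0$ or $p>de$. If $N\ge2d$, then $\operatorname{Mor}_e(\mathbb P^1,X)$ has pure dimension $(N-d)e+N-2$. If $N\ge 2d+1$, it is irreducible.*
2. *Suppose $N\ge2d+1$. For every smooth connected projective curve $C$ of genus $g$ and every $e\ge e_0(d,N,g,p)$, the scheme $\operatorname{Mor}_e(C,X)$ is irreducible of dimension $(N-d)e+(N-2)(1-g)$.*

For the arithmetic theorem, let $C/\mathbb F_q$ be a smooth projective geometrically connected curve of genus $g$, with function field $K$. Let $X$ be defined over $K$ by a form $f$. After clearing denominators, the coefficients of $f$ are sections of a line bundle $M$ of degree $\mu\ge0$. Put
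$$\chi(e)=(N-d)e+(N-1)(1-g)-\mu .$$
The height of a point of $X(K)$ is the degree of the corresponding map $C\to\mathbb P^n$.

For a place $v$, let $\pi_v$ be a uniformizer and $q_v$ the size of the residue field. Trivialize $M$ at $v$. For $U\subset \mathbb P^n(K_v)$ open and closed, set
$$\tau_v(U)=\lim_{m\to\infty}q_v^{m}\operatorname{vol}\{x\in\mathcal O_v^N\text{ primitive}: [x]\in U,\ f(x)\equiv0 \bmod \pi_v^m\}.$$
Since $X$ is smooth, this defines a measure on $X(K_v)$ with everywhere positive density. The product $\tau=\prod_v\tau_v$ is Peyre's Tamagawa measure, up to normalization.

**Theorem B.** *Suppose that*
$$p\nmid d,\qquad N\ge2d+1,\qquad q\ge (d+1)^{4N(d-1)/(N-2d)}. \tag{1}$$
*(The last condition holds whenever $q\ge(d+1)^{8d^2}$.) There is $\eta>0$ such that, for every smooth $X/K$ and every open and closed $\Omega\subset\prod_vX(K_v)$,*
$$\#\{P\in X(K)\cap\Omega\text{ of height }e\}=\frac{\#\operatorname{Pic}^0(C)}{q-1}\,q^{\chi(e)}\big(\tau(\Omega)+O(q^{-\eta e})\big).$$
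*The implied constant is independent of $e$. In particular, $X$ satisfies the Hasse principle and weak approximation.*

Theorem 5.1 below also treats equations $f(x)=y$. Under (1), it gives the asymptotic in Waring's problem with $2d+1$ summands, improving [Sa].

**Sharpness.** The smooth hypersurface $\sum_i(-1)^ix_i^d=0$ contains a linear space $\Lambda\cong\mathbb P^{\lfloor N/2\rfloor-1}$. If $5\le N\le 2d$, then $\Lambda$ has $\gg q^{(N-d)e}$ points of height $e$. It also has neighbourhoods $\Omega$ of arbitrarily small measure, so the formula of Theorem B fails. If $4\le N\le2d-2$, maps to $\Lambda$ violate the dimension formula of Theorem A for large $e$.

We do not decide the dimension statement for $N=2d-1$, irreducibility for $N\in\{2d-1,2d\}$, or Theorem B for small $q$.

Finally, let $V_m(X)$ be the scheme of pointed lines with contact of order at least $m$ with $X$ at the marked point. The next theorem answers [BM, Question 1.1]. The cases $m=5$ and $m=6$ are in [PRST] and [BM].

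**Theorem C.** *Work over an algebraically closed field of characteristic zero. If $1\le m\le\min(d,n)+1$, every component of $V_m(X)$ has dimension $2n-m-1$. Consequently a smooth hypersurface of degree $d\ge 2s+1$ in $\mathbb P^{2s+1}$, $s\geq1$, contains $O_s(d^{s+1})$ linear spaces of dimension $s$.*

Its proof, in §7, adapts Yu's method and is independent of the rest of the paper.

### Method

We use the circle method on a curve, as formulated in [H1, Sa]. Following Pugin and Sawin (see [Sa]), we bound the normalized exponential sum at a frequency $\alpha$ by roughly $q^{-c(\alpha)/2}$. Here $c(\alpha)$ is the codimension of a critical locus.

The new ingredient is an estimate in families: *the frequencies with $c(\alpha)\le c$ form a set of dimension at most about $dc/N$.* The sum over frequencies then behaves like $\sum_c q^{(d/N-1/2)c}$, which converges exactly when $N>2d$. In characteristic zero the estimate follows from a degeneration and a Wronskian (§2). In fixed positive characteristic the Wronskian may vanish, and we use additive group actions instead (§3).

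## 2. Critical loci in families

In §§2–3 the ground field $k$ is algebraically closed. Let $C$, $M$, $\mu$ and $f$ be as above, now over $k$. Call $P\in C$ *good* if the specialized form $f_P$ is nonsingular, that is, if $\nabla f_P$ vanishes only at $0$. All but finitely many points are good.

For a form $F$ of degree $d$ on a vector space, let $\operatorname{Crit}F$ be the zero set of its partial derivatives. Let $c(F)$ be its codimension. Since $\operatorname{Crit}F$ is a cone, $c(F)$ cannot increase under specialization of $F$. It is additive for sums of forms in disjoint variables. It cannot increase on restriction to a subspace, as one sees by scaling the complementary variables to zero.

For a line bundle $L$ of degree $e$, put
$$B=M\otimes L^d,\qquad V=H^0(L)^N,\qquad E=H^0(B)^\vee .$$
Each $\alpha\in E$ defines a form $F_\alpha(x)=\alpha(f(x))$ on $V$. Write $c(\alpha)=c(F_\alpha)$. For an irreducible closed $A\subset E$, let $c(A)$ be the maximum of $c$ on $A$, which is also its generic value.

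**Proposition 2.1.** *Let $e\ge2g$, and let $A\subset E$ be irreducible and closed.*

*(a) If $p=0$ or $p>\deg B$, then $\dim A\le \frac dN c(A)+\mu+2dg$.*

*(b) If $p>0$ and $\varepsilon>0$, then $\dim A\le\frac dN c(A)+\varepsilon e+O_{d,g,\mu,p,\varepsilon}(1)$.*

For an effective divisor $Z$, let $E_Z$ be the kernel of the restriction $E\to H^0(B(-Z))^\vee$. Let $A_Z$ be the closure of the image of $A$, and put
$$\varphi_A(Z)=\dim A-\dim A_Z .$$
Thus $\varphi_A(Z+Z')=\varphi_A(Z)+\varphi_{A_Z}(Z')$. The number $c(A_{dZ})$ is always taken with respect to $L(-Z)$.

**Lemma 2.2.** *If $P$ is good and $0\le J\le e-2g+1$, then*
$$c(A)\ge c(A_{dJP})+N\cdot\#\{0\le j<J:\ \varphi_A((dj+1)P)>\varphi_A(djP)\}.$$

*Proof.* By induction it suffices to treat $J=1$ with $e\ge2g$. Restriction to $H^0(L(-P))^N$ gives $c(A)\ge c(A_{dP})$. So suppose $\varphi_A(P)=1$. Then $A$ is invariant under translation by the line $E_P$, which is spanned by evaluation at $P$.

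Choose $\ell\in H^0(L)$ with $\ell(P)\ne0$. Write $x=\ell w+x'$, with $w\in k^N$ and $x'\in H^0(L(-P))^N$. For $\alpha\in A$ and $\epsilon\neq0$, the functional $\alpha+\epsilon^{-d}\operatorname{ev}_P$ lies in $A$. With $\operatorname{ev}_P$ suitably normalized,
$$F_{\alpha+\epsilon^{-d}\operatorname{ev}_P}(\epsilon\ell w+x')=f_P(w)+F_\alpha(\epsilon\ell w+x').$$
At $\epsilon=0$ the right side becomes $f_P(w)+F_\alpha(x')$. For general $\alpha$, the critical locus of this form has codimension $N+c(A_{dP})$. Semicontinuity finishes the proof. ∎

*Proof of Proposition 2.1(a).* Let $\alpha$ be a smooth point of $A$. Let $W\subset H^0(B)$ be the annihilator of $T_\alpha A$. Its dimension is $w=de+\mu+1-g-\dim A$.

Since $p=0$ or $p>\deg B$, the vanishing orders of $W$ at a general point $P$ are $0,\dots,w-1$ [SV, §1]. So for $i\ge w$ the map $T_\alpha A\to H^0(B(-iP))^\vee$ is surjective, and $A_{iP}$ is the whole space.

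Hence every integer $j$ with $w/d\le j\le e-2g$ is counted in Lemma 2.2. It follows that
$$\frac{c(A)}N\ge e-2g+1-\frac{w+d-1}{d}=\frac{\dim A-\mu+g}{d}-2g. \qquad ∎$$

## 3. Fixed positive characteristic

Let $p>0$. If $\deg Z\le\deg B-2g+1$, then $\dim E_Z=\deg Z$. For an integer $m$ in this range, write $\varphi_A(m)$ for the value of $\varphi_A(mP)$ at a general point $P$. Put
$$\Gamma(A)=\{0\le i\le \deg B-2g:\ \varphi_A(i+1)>\varphi_A(i)\}.$$
To use Lemma 2.2, we need $\Gamma(A)$ to contain its share of multiples of $d$. The next lemma provides them. It is a nonlinear substitute for the $p$-adic criterion of [SV].

**Lemma 3.1.** *Let $m$ be a power of $p$ with $2m\le\deg B-2g$, and let $s=\varphi_A(m)$. Suppose that $\varphi_A(mP+mQ)=2s$ for general $(P,Q)$. Then there is a set $\Sigma\subset\{0,\dots,m-1\}$ of size $s$ such that*
$$i+jm\in\Gamma(A)\quad\text{whenever } i\in\Sigma,\ j\ge2,\ i+jm\le\deg B-2g .$$

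*Proof.* We use generic points in a large algebraically closed extension of $k$. Recall that a generic point of a variety lies on only one geometric component of the fibre through it.

Let $(\alpha,P)$ be generic in $A\times C$. Write the component of $A\cap(\alpha+E_{mP})$ through $\alpha$ as $\alpha+G(\alpha,P)$. Then $G(\alpha,P)$ contains $0$ and has dimension $s$.

*Step 1: for generic $(\alpha,P,Q)$,*
$$\alpha+G(\alpha,P)+G(\alpha,Q)\subset A. \tag{2}$$

Let $\alpha+Y$ be the component through $\alpha$ of $A\cap(\alpha+E_{mP}\oplus E_{mQ})$. By hypothesis $\dim Y=2s$. By uniqueness of this component, $Y$ contains $G(\alpha,P)$ and $G(\alpha,Q)$.

The fibres of $A\to A_{mP}$ have dimension at least $s$ at every point. Hence the general fibre of $Y\to E_{mQ}$ has dimension at least $s$. The closure of the image is therefore irreducible of dimension at most $s$. It contains $G(\alpha,Q)$, so it equals $G(\alpha,Q)$.

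The same holds for $P$. Thus $Y\subset G(\alpha,P)\times G(\alpha,Q)$, with equality by dimension. This proves (2).

*Step 2: a group.* Fix a generic $\alpha$, and let $k_1=\overline{k(\alpha)}$. For $P$ generic over $k_1$, write $G_P=G(\alpha,P)$.

Choose $Q_1$ generic, then $v_1$ generic in $G_{Q_1}$. The point $\alpha_1=\alpha+v_1$ lies in $A$ and specializes to $\alpha$, so it is generic in $A$ over $k$. For $P$ generic over all these data, (2) gives $\alpha_1+G_P\subset A$. Hence $G(\alpha_1,P)=G_P$.

We can therefore repeat the construction at $\alpha_1$. By induction, $\alpha+v_1+\dots+v_l\in A$ for all $l$, where the $(Q_i,v_i)$ are independent copies of $(Q_1,v_1)$ over $k_1$.

Let $T\subset E_{k_1}$ be the irreducible variety with generic point $v_1$. It contains $G_P$, and hence $0$. The closures of the sums $T+\dots+T$ stabilize to a closed submonoid $G$ of $E_{k_1}$, which is necessarily a subgroup. So $G$ is defined over $k_1$, and
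$$\alpha+G\subset A,\qquad G_P\subset G.$$
By the definition of $G_P$, it is then the reduced identity component of $G\cap E_{mP}$.

*Step 3: differentiating one-parameter subgroups.* A smooth connected commutative unipotent group killed by $p$, over an algebraically closed field, is a vector group [Sp, §3.4]. So $G_P\cong\mathbb G_a^s$ over $k_2=\overline{k_1(P)}$. Applying the same fact to $E/G$ shows that $G$ is cut out by additive polynomials over $k_1$.

Choose a separating variable on $C$ and a rational trivialization of $B$. Let $\delta_i\in E\otimes k_2$ send a section to its $i$-th Hasse derivative at $P$. For $i\le\deg B-2g$, the functionals $\delta_0,\dots,\delta_i$ form a basis of $E_{(i+1)P}$. The *index* of a nonzero combination of them is the largest subscript that occurs.

A nonzero homomorphism $\mathbb G_a\to G_P$ has the form
$$v(u)=\sum_{r=0}^{a}v_r\,u^{p^r},\qquad v_r\in E_{mP},\quad v_a\ne0.$$
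Assign it the weight $ma+\operatorname{index}(v_a)$. Choose homomorphisms $v^1,\dots,v^s$ giving an isomorphism $\mathbb G_a^s\to G_P$, with minimal total weight. Their leading coefficients have distinct indices. Otherwise, a substitution of the form $v^1(u)\mapsto v^1(u)-v^2(\lambda u^{p^{a_1-a_2}})$, with $a_1\ge a_2$, would lower the weight. Let $\Sigma$ be this set of $s$ indices.

Fix $i\in\Sigma$ and the corresponding homomorphism $v$. Taylor expansion is a $k_1$-algebra homomorphism $k_1(P)\to k_1(P)[[h]]$. By Hensel's lemma and extraction of $p$-power roots, it extends to
$$\Theta:k_2\to\bigcup_l k_2[[h^{1/p^l}]],$$
and $\Theta(z)$ has constant term $z$. The composition rule for Hasse derivatives gives
$$\Theta(\delta_l)=\sum_{t\ge0}\binom{l+t}{t}\delta_{l+t}\,h^t. \tag{3}$$

Write $\Theta(v_r)=\sum_\gamma v_{r,\gamma}h^\gamma$. Every additive equation of $G$ vanishes on $\sum_{r,\gamma}v_{r,\gamma}h^\gamma u^{p^r}$. Taking $p$-th powers preserves the ratio of the exponents of $h$ and $u$. So each equation vanishes separately on the terms with any given ratio $\theta$. Consequently
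$$v_{[\theta]}(u)=\sum_{r=0}^a v_{r,\theta p^r}\,u^{p^r}$$
takes values in $G$.

Take $\theta=jm/p^a$, with $j$ as in the statement. By Lucas's theorem, $\binom{i+jm}{jm}\equiv1\pmod p$. So by (3), the coefficient $v_{a,jm}$ has index exactly $i+jm$. For $r<a$, a nonzero coefficient $v_{r,\theta p^r}$ has index at most $m-1+jm/p<jm$.

Thus $\alpha+v_{[\theta]}(u)$ is a curve in $A\cap(\alpha+E_{(i+jm+1)P})$ that is nonconstant modulo $E_{(i+jm)P}$. Its image in $A_{(i+jm)P}$ is a curve through the generic point, and is contracted in $A_{(i+jm+1)P}$. Hence $i+jm\in\Gamma(A)$. ∎

*Proof of Proposition 2.1(b).* We first record a monotonicity property:
$$\varphi_{A_Z}(m)\ge\varphi_A(m)\qquad\text{if }\deg Z+m\le\deg B-2g+1. \tag{4}$$
Indeed, $E_Z\cap E_{mP}=0$ for $P\notin Z$. So $A\to A_Z$ embeds each fibre of $A\to A_{mP}$ into a fibre of $A_Z\to A_{Z+mP}$.

Fix an integer $R\ge4d/\varepsilon$. Fix powers $m_0<\dots<m_R$ of $p$ with $m_0\ge d$ and $m_{i+1}\ge(d+2)Rm_i$. As long as $\deg L\ge2g+2m_R$, perform the following step.

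Put $\rho_i=\varphi_A(m_i)/m_i\in[0,1]$, and choose $i<R$ with $\rho_{i+1}\le\rho_i+1/R$. Set $J=\lfloor m_{i+1}/d\rfloor$, so that $dJ\ge m_{i+1}-m_i\ge m_{i+1}/2\geq m_i$. For a general point $Q$, replace $(L,A)$ by
$$(L',A')=(L(-JQ),\,A_{dJQ}).$$
In every step $c(A')\le c(A)$, and
$$\dim A-\dim A'\le\varphi_A(m_{i+1})\le(\rho_i+1/R)\,m_{i+1}. \tag{5}$$

By (4), the integers $\varphi_A(m_l)\in[0,m_l]$ never decrease during the process. Call a step *stable* if none of them changes. At most $m_0+\dots+m_R$ steps are unstable, and each of these lowers the dimension by at most $m_R$.

In a stable step, (4) gives
$$\varphi_A(m_i)\le\varphi_{A_{m_iQ}}(m_i)\le\varphi_{A'}(m_i)=\varphi_A(m_i).$$
So Lemma 3.1 applies with $m=m_i$.

Put $\omega=m_{i+1}/m_i$. For each $i_0\in\Sigma$, the integers $i_0+jm_i$ with $2\le j\le\omega-2$ lie in $\Gamma(A)\cap[0,dJ)$. Since $p\nmid d$, at least $(\omega-d-2)/d$ of them are multiples of $d$. Lemma 2.2 gives
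$$\tfrac dN\big(c(A)-c(A')\big)\ge\rho_im_i(\omega-d-2)\ge(\rho_i-1/R)\,m_{i+1}.$$
Together with (5), this yields
$$\dim A-\dim A'\le\tfrac dN\big(c(A)-c(A')\big)+4dJ/R .$$

Now sum over all steps. The numbers $J$ add up to at most $e$. The final variety has dimension at most $d(2g+2m_R)+\mu+1$. This proves (b). ∎

## 4. Exponential sums

From now on $C,M,f,L$ are defined over $\mathbb F_q$, with $e\geq 2g$ and $N\ge2d$. Sums over $V$ and $E$ run over $\mathbb F_q$-points. Let $\psi$ be a nontrivial additive character of $\mathbb F_q$, and put $\nu=\dim V$.

**Lemma 4.1** (Katz [K1, K2]). *Let $G$ be a polynomial of degree at most $d$ on $V$, with degree-$d$ part $F$. Then*
$$q^{-\nu}\Big|\sum_{x\in V}\psi(G(x))\Big|\le3(d+2)^{\nu+1}q^{-c(F)/2}.$$

*Proof.* We recall the argument. We may assume $c=c(F)>0$. By Bertini's theorem, over $\overline{\mathbb F}_q$ there is a $c$-dimensional subspace $U$ on which $F$ is nonsingular. On each translate of $U$, the compactly supported cohomology of the Artin–Schreier sheaf $\mathcal L_{\psi(G)}$ is concentrated in degree $c$ [D1, 8.4–8.5].

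The Leray spectral sequence for $V\to V/U$ then gives $H^i_c(V,\mathcal L_{\psi(G)})=0$ for $i>2\nu-c$. The group $H^i_c$ has weights at most $i$ [D2]. The sum of the Betti numbers is at most $3(d+2)^{\nu+1}$ by [K2, Theorem 12]. Apply the trace formula. ∎

Let $b$ be a number such that
$$\dim A\le\tfrac dNc(A)+b$$
for all irreducible closed $A\subset E_{\overline{\mathbb F}_q}$. Proposition 2.1 provides values of $b$.

**Lemma 4.2.** *For each integer $0\le c\le\nu$, at most $d^\nu q^{dc/N+b}$ points $\alpha\in E(\mathbb F_q)$ have $c(\alpha)=c$.*

*Proof.* The set $I=\{(\alpha,x):x\in\operatorname{Crit}F_\alpha\}$ is cut out in $E\times V$ by $\nu$ equations of degree $d$. Let $U\subset V_{\overline{\mathbb F}_q}$ be a general affine subspace of dimension $c$. It meets $\operatorname{Crit}F_\alpha$ for each of the finitely many $\alpha$ being counted. So these $\alpha$ lie in the closure $Y$ of the projection of $I\cap(E\times U)$ to $E$.

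Let $I'$ be a component of $I$, and let $A$ be the closure of its image in $E$. Then $\dim I'\le\dim A+\nu-c(A)$. Hence the image of $I'\cap(E\times U)$ has dimension at most
$$\min\{\dim A,\ \dim A+c-c(A)\}\le dc/N+b.$$
Here one uses the first entry if $c(A)\le c$, and the second otherwise.

So $\dim Y\le dc/N+b$. By Bézout's theorem, the degrees of the components of $Y$ add up to at most $d^\nu$. Finally, an affine variety over $\overline{\mathbb F}_q$ of degree $\Delta$ and dimension $a$ has at most $\Delta q^a$ points with coordinates in $\mathbb F_q$. ∎

Combining the two lemmas, we obtain the following. For any polynomials $G_\alpha$ of degree at most $d$ with degree-$d$ parts $F_\alpha$, and any $c_0$,
$$\sum_{c(\alpha)\ge c_0}q^{-\nu}\Big|\sum_{x\in V}\psi(G_\alpha(x))\Big|\ \ll_d\ (\nu+1)\,\big(d(d+2)\big)^{\nu}\,q^{\,b-(1/2-d/N)c_0}. \tag{6}$$

We also need a lower bound for $c(\alpha)$ on the minor arcs.

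**Lemma 4.3.** *Let $2g+d\le\kappa\le e$. Suppose that $\alpha\in E(\mathbb F_q)$ does not vanish on $H^0(B(-Z))$ for any effective $\mathbb F_q$-divisor $Z$ of degree $e-\kappa$. Then*
$$c(\alpha)\ge\frac N{d-1}\,(e-2\kappa-\mu-dg).$$

*Proof.* Choose a line bundle $L_0$ of degree $\kappa$ on $C$. One exists because the ground field is finite. Consider the pairing
$$H^0(ML^{d-1}L_0)\times H^0(LL_0^{-1})\to\mathbb F_q,\qquad(z,u)\mapsto\alpha(zu).$$
Its right kernel is zero: a nonzero $u$ in it would contradict the hypothesis with $Z=\operatorname{div}u$. So its rank is at least $e-\kappa+1-g$.

Extend scalars to $\overline{\mathbb F}_q$ and fix a good point $P$. The order of a vector at $P$ means the least vanishing order of its coordinates. Let $\mathcal J$ be the set of orders of nonzero elements of $\operatorname{Crit}F_\alpha$.

Take a basis of $H^0(L)$ with distinct orders at $P$. Let $U$ be the span of the basis elements whose orders are not in $\mathcal J$. Then $U^N$ meets the cone $\operatorname{Crit}F_\alpha$ only at $0$. So
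$$|\mathcal J|\ge e+1-g-c(\alpha)/N.$$

If $x\in\operatorname{Crit}F_\alpha$ has order $j$, then some $\partial_if(x)$ has order exactly $(d-1)j$. Since $\alpha$ kills $\partial_if(x)H^0(L)$, the left kernel of the pairing contains $\partial_if(x)H^0(L_0)$. It therefore contains sections of each order $(d-1)j+l$ with $0\le l\le d-2$. So the left kernel has dimension at least $(d-1)|\mathcal J|$, and
$$e-\kappa+1-g\le\big(\mu+(d-1)e+\kappa+1-g\big)-(d-1)\big(e+1-g-c(\alpha)/N\big).$$
Rearranging gives the claim. ∎

## 5. The asymptotic formula

Fix an effective divisor $D$. Let $y\in H^0(B)$ and $\xi\in H^0(L|_D)^N$. After trivializing $L$ and $M$ at $v$, put
$$\sigma_v=\lim_{m\to\infty}q_v^m\operatorname{vol}\{x\in\mathcal O_v^N:\ x\equiv\xi\bmod D,\ f(x)\equiv y\bmod\pi_v^m\}.$$

**Theorem 5.1.** *Assume (1). There is $\eta=\eta(d,N,q)\in(0,1/4]$ such that, for $e\ge0$,*
$$\#\{x\in H^0(L)^N:\ f(x)=y,\ x|_D=\xi\}=q^{\chi(e)}\Big(\prod_v\sigma_v+O(q^{-\eta e})\Big).$$
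*The product converges absolutely and is $O(1)$. The implied constants depend only on $C$, $f$ and $D$.*

*Proof.* The bounds on the product proved below hold for every $e$, so for the formula we may assume that $e$ is large. Then $\dim V-\dim E=\chi(e)$. By orthogonality, the count equals $q^{\chi(e)}\sum_{\alpha\in E}S(\alpha)$, where
$$S(\alpha)=q^{-\nu}\sum_{x\in V,\ x|_D=\xi}\psi\big(\alpha(f(x)-y)\big).$$
Call $\alpha$ *major* if it vanishes on $H^0(B(-Z))$ for some effective $\mathbb F_q$-divisor $Z$ of degree at most $e_1=e-\deg D-2g$. Otherwise call it *minor*.

*Minor arcs.* Choose $x_0\in V$ with $x_0|_D=\xi$, and write $x=x_0+z$ with $z\in H^0(L(-D))^N$. As a polynomial in $z$, the phase has degree-$d$ part $F_{\alpha'}$, where $\alpha'$ is the restriction of $\alpha$ to $H^0(B(-dD))$. The map $\alpha\mapsto\alpha'$ has fibres of size at most $q^{d\deg D}$.

If $\alpha$ is minor, Lemma 4.3 applies to $L(-D)$ and $\alpha'$ with $\kappa=d\deg D+2g+d$. So $c(\alpha')\ge Ne/(d-1)-O(1)$. Applying (6) to $L(-D)$ gives
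$$\sum_{\alpha\text{ minor}}|S(\alpha)|\ \ll\ e\,\big(d(d+2)\big)^{Ne}\,q^{\,b-\frac{N-2d}{2(d-1)}e+O(1)}. \tag{7}$$
Both constants in (7) depend only on $d,N,g,\mu,\deg D$. We have not yet used the lower bound on $q$.

By (1), $q^{(N-2d)/(2(d-1))}\ge(d+1)^{2N}>(d(d+2))^N$. By Proposition 2.1(b), we may take $b=\varepsilon e+O(1)$ with $\varepsilon$ arbitrarily small. So (7) is $O(q^{-\eta e})$ for some $\eta>0$.

*Major arcs.* Consider finitely supported families $\beta=(\beta_v)$ of continuous $\mathbb F_q$-linear functionals on the completed stalks of $B$. Let $m(\beta_v)$ be the least $m\ge0$ such that $\beta_v$ kills the multiples of $\pi_v^m$. Put $Z(\beta)=\sum_v m(\beta_v)\,v$.

The map $\beta\mapsto\sum_v\beta_v\in E$ is a bijection from $\{\beta:\deg Z(\beta)\le e_1\}$ onto the major arcs. It is injective because $H^0(B)\to H^0(B|_Z)$ is surjective whenever $\deg Z\le2e_1$. For such $\beta$, the map $H^0(L)\to H^0(L|_{Z(\beta)+D})$ is surjective. Hence $S(\beta)=\prod_vS_v(\beta_v)$, where
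$$S_v(\beta_v)=\int_{x\in\mathcal O_v^N,\ x\equiv\xi\bmod D}\psi\big(\beta_v(f(x)-y)\big)\,dx.$$

We bound these integrals. By smoothness and compactness, the valuation of $\nabla f$ on primitive vectors is at most some integer $a_v$. At places of good reduction we take $a_v=0$. Put $w_v=2a_v+2+\operatorname{mult}_vD$ and $m=m(\beta_v)$.

Consider the vectors $x=\pi_v^jx'$ with $x'$ primitive, where $m-dj\ge w_v$. Divide the $x'$ into classes modulo $\pi_v^r$, where $r=m-dj-a_v-1$. The congruence condition is constant on each class. Since $2r\ge m-dj$, the phase is affine-linear modulo $\pi_v^m$ on each class. Its linear part takes every value in $\pi_v^{m-1}\mathcal O_v$. So each class contributes zero. Only the vectors with $m-dj<w_v$ remain, and therefore
$$|S_v(\beta_v)|\le q_v^{-N\lceil(m-w_v+1)/d\rceil}. \tag{8}$$

There are at most $q_v^m$ functionals with $m(\beta_v)=m$. Since $N>2d$, it follows that for each $v$ the sum
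$$T_v=\sum_{\beta_v\ne0}q_v^{m(\beta_v)/4}\,|S_v(\beta_v)|$$
is bounded independently of $L,y,\xi$.

Now let $v\notin D$ be a place of good reduction, so that $w_v=2$.

- For $m=1$, Deligne's bound [D1, 8.4] gives $|S_v|\le(d-1)^Nq_v^{-N/2}$. As $N\ge5$, these terms contribute $O_{d,N}(q_v^{-5/4})$ to $T_v$.
- For each $j\ge1$, there are $d$ values of $m$ with $\lceil(m-1)/d\rceil=j$. By (8), each contributes at most $q_v^{5(dj+1)/4-Nj}\le q_v^{-5j/4}$.

So at all such places
$$T_v\ll_{d,N}q_v^{-5/4},\qquad\text{while}\qquad\sum_vq_v^{-5/4}\ll_gq^{-1/4}. \tag{9}$$

It follows that $\sum_\beta q^{\deg Z(\beta)/4}\prod_v|S_v(\beta_v)|=O(1)$. The major arcs therefore contribute
$$\prod_v\sum_{\beta_v}S_v(\beta_v)+O(q^{-e/4}).$$
By orthogonality, $\sum_{\beta_v}S_v(\beta_v)=\sigma_v$. ∎

**Waring's problem.** Suppose that $f$ has constant coefficients and $D=0$. Deligne's bound, Hensel's lemma and (1) give
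$$\sigma_v\ge1-(d-1)^Nq_v^{1-N/2}-q_v^{1-N}>0 .$$
So $\prod_v\sigma_v$ is bounded below uniformly in $y$ and $L$. Taking $f=\sum x_i^d$ gives the asymptotic announced in §1.

*Proof of Theorem B.* By additivity, we may assume that $\Omega$ is defined by prescribing the reduction $\bar\xi\in\mathbb P^n(\mathcal O_D)$ modulo a divisor $D\ne0$.

A point of $X(K)\cap\Omega$ of height $e$ is given by a class $L\in\operatorname{Pic}^e(C)$ and a vector $x\in H^0(L)^N$, unique up to $\mathbb F_q^\times$. The conditions on $x$ are that it has no base point, that $f(x)=0$, and that $x|_D$ is one of the finitely many lifts $\xi$ of $\bar\xi$.

Fix $L$ and $\xi$. We remove base points outside $D$ by inclusion–exclusion. Let $Z$ be a reduced divisor of degree $j$ disjoint from $D$. By Theorem 5.1 for $L(-Z)$, the number of solutions vanishing on $Z$ is
$$q^{\chi(e)-(N-d)j}\prod_v\sigma_v+O\big(q^{(N-d-\eta)(e-j)}\big).$$
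The $\sigma_v$ do not depend on $Z$, because $y=0$. The estimate remains true for $j>e$, when there are no solutions.

There are $O(q^j)$ such divisors $Z$, and $N-d-\eta>1$. So the number of solutions without base points is
$$q^{\chi(e)}\Big(\prod_{v\in D}\sigma_v\prod_{v\notin D}(1-q_v^{d-N})\sigma_v+O(q^{-\eta e})\Big).$$

For $v\notin D$, the substitution $x=\pi_vx'$ shows that imprimitive vectors contribute $q_v^{d-N}\sigma_v$ to $\sigma_v$. Hence $(1-q_v^{d-N})\sigma_v=\tau_v(X(K_v))$. Summing the main term over $\xi$ therefore gives $\tau(\Omega)$. Summing over $L$ and dividing by $q-1$ gives the formula.

If $\Omega\ne\emptyset$, every local factor of $\tau(\Omega)$ is positive. By absolute convergence, $\tau(\Omega)>0$. This gives the Hasse principle and weak approximation. ∎

## 6. Proof of Theorem A

Now $f$ has constant coefficients and $M=\mathcal O_C$. For $L$ of degree $e\ge 2g$, let
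$$Y_L=\{x\in H^0(L)^N:f(x)=0\}.$$
Every component of $Y_L$ has dimension at least $\chi(e)$.

**Claim.** In the situations of Theorem A, allowing also $e=0$ in part 1, we have $\dim Y_L=\chi(e)$. Moreover $Y_L$ is irreducible if $N\geq2d+1$.

Fix $e$. Spread $(C,L,f)$ out over a finitely generated subring of the ground field, inverting $d\cdot(de)!$ if $p=0$. The number and dimensions of the geometric components of the fibres of $Y_L$ are constant over a dense open subset of the base. So we may specialize to a finite field, keeping $C$ and $X$ smooth.

By the Lang–Weil estimates, it suffices to study
$$q^{-\chi(e)}\#Y_L(\mathbb F_q)=\sum_\alpha S(\alpha)$$
as $\mathbb F_q$ runs through the extensions of that field. If this quantity is bounded, then $\dim Y_L=\chi(e)$. If it tends to $1$, then $Y_L$ is also geometrically irreducible.

In part 1, Proposition 2.1(a) allows $b=0$. In particular the cone $\{\alpha:c(\alpha)=0\}$ is $\{0\}$. So (6) gives
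$$\sum_\alpha S(\alpha)=1+O_{d,N,e}\big(q^{d/N-1/2}\big).$$
This is bounded if $N\ge2d$ and tends to $1$ if $N>2d$.

In part 2, take $D=0$. Every place has good reduction, so by (9) the major arcs contribute $1+O(q^{-1/4})$. If the original characteristic is zero, we may take $b=2dg$ in (7). Otherwise we may take $b=e/(4d)+O_{d,g,p}(1)$. In both cases the exponent of $q$ in (7) is negative once $e\ge e_0(d,N,g,p)$. For such a fixed $e$, the minor arcs contribute $o(1)$ as $q\to\infty$. This proves the claim.

Increase $e_0$ by one, so that the claim also applies to each $L(-P)$. The vectors in $Y_L$ with a base point then form a set of dimension at most $1+\chi(e-1)<\chi(e)$.

Hence every fibre of $\operatorname{Mor}_e(C,X)\to\operatorname{Pic}^e(C)$ is nonempty of pure dimension $\chi(e)-1$, and is irreducible if $N\ge2d+1$. By deformation theory, every component of $\operatorname{Mor}_e(C,X)$ has dimension at least
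$$(N-d)e+(N-2)(1-g)=\chi(e)-1+g.$$
So every component has exactly this dimension and dominates $\operatorname{Pic}^e(C)$. If $N\ge2d+1$, every component contains the general fibre, so there is only one. ∎

## 7. Proof of Theorem C

The use of the Gauss map and the Chern class inequality below are due to Yu [Y]. We apply them along the locus of contact points.

Let $W$ be a component of $V_m(X)$, with its reduced structure, and let $w=\dim W$. The scheme $V_m(X)$ is locally cut out by $m$ equations in the variety of pointed lines, so $w\ge2n-m-1$. Suppose that $w\ge2n-m$. In particular $w\ge n-1$.

Let $Y\subset\mathbb P^n$ be the variety swept out by the lines of $W$. Put $y=\dim Y$ and $r=n-y$. The Gauss map of $Y$ sends a smooth point to the tangent space of the affine cone. On the target Grassmannian we have the tautological sequence
$$0\to\mathcal A\to\mathcal O^{N}\to\mathcal B\to0,\qquad\operatorname{rk}\mathcal B=r.$$
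For general $(\ell,P)\in W$, the Gauss map extends to the whole line $\ell$. Put $a=\deg\mathcal B|_\ell\ge0$.

Consider the parametrizations $x_0+tx_1$ of members of $W$ that send $t=0$ to the marked point. They form a variety of dimension $w+3$. At a general point, its tangent vectors are sections of
$$\mathcal K=\ker\big(\nabla f:\mathcal A|_\ell(1)\to\mathcal O_\ell(d)|_{mP}\big).$$
By generic smoothness, they generate $\mathcal K$ generically. So $H^1(\mathcal K)=0$. If $j$ is the length of the image of $\nabla f$, Riemann–Roch gives
$$w\le2y-1-a-j. \tag{10}$$

If $\nabla f(P)$ is nonzero on $\mathcal A_P$, then $j=m$, and (10) contradicts $w\ge2n-m$. So $\nabla f(P)$ kills $\mathcal A_P$, and in particular $r\ge1$. We will show that $a\ge d-1$. Then (10) gives $w\le2n-d-2\le2n-m-1$, a contradiction.

Fix a general point $Q\in Y$. Take a component of the family of members of $W$ whose line contains $Q$, and let $T$ be its normalization. It is projective of dimension $t=w+1-y\ge r$. Let $U\to T$ be the universal line. It has a section $T_0$ given by $Q$ and a section $T_1$ given by the marked point. Write $H$ for the pullback of the hyperplane class of $\mathbb P^n$.

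Since $U$ is normal, the Gauss map on $U$ is defined outside codimension two. It is therefore defined along a general fibre and at the generic point of $T_1$. It is defined and constant along $T_0$.

A general Plücker hyperplane thus pulls back to a Weil divisor that misses $T_0$ and has degree $a$ on a general fibre. Since $\operatorname{Cl}(U)=\operatorname{Cl}(T)\oplus\mathbb ZH$ and $H|_{T_0}=0$, this divisor has class $aH$.

Restrict to $T_1$, and pass to a resolution $T'$ on which the Gauss map is a morphism. On $T'$ we get
$$c_1(\mathcal B)=aH-\Delta,\qquad\Delta\text{ effective}.$$
Also $H^t>0$ on $T'$, since a marked point different from $Q$ determines the line.

The gradient of $f$ induces a surjection $\mathcal B\to\mathcal O((d-1)H)$ on $T'$. Hence $c_r(\mathcal B^\vee((d-1)H))=0$. With $I_i=H^{t-i}c_i(\mathcal B)$, this gives
$$\sum_{i=0}^r(-1)^i(d-1)^{r-i}I_i=0. \tag{11}$$

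As $\mathcal B$ is globally generated, the Schur classes $c_i$ and $c_1c_i-c_{i+1}$ are nonnegative on effective cycles [F, Example 12.1.7]. So for $i<r$,
$$0\le I_{i+1}\le H^{t-i-1}c_1(\mathcal B)c_i(\mathcal B)\le aI_i .$$
Since $I_0>0$, pairing consecutive terms shows that the left side of (11) is positive if $a<d-1$. Thus $a\ge d-1$, which proves the dimension statement.

For the last assertion we use the computation of [St, PRST]. Take $n=2s+1$ and $m=2s+2$, and let $\lambda$ be the Plücker class on the variety of pointed lines. The pointed lines in an $s$-plane of $X$ form a variety of dimension $2s-1$, hence a component of $V_m(X)$. The product of nef classes $H^s\lambda^{s-1}$ has degree $1$ on this component.

Since $V_m(X)$ has the expected dimension, its class is the top Chern class of the bundle of principal parts defining it. So the number of $s$-planes is at most
$$\int H^s\lambda^{s-1}\prod_{i=0}^{2s+1}\big((d-2i)H+i\lambda\big).$$
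As $H^{2s+2}=0$, this is a polynomial in $d$ of degree at most $s+1$. ∎
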